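# Squarefree determinants and the Galois group of a random matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We develop a squarefree sieve for determinants of random matrices whose entries have a fixed, non-uniform law. Over finitely generated Dedekind domains of positive characteristic, it gives Cohen–Lenstra universality at all primes simultaneously, including the probability that the determinant is squarefree. Applied to $tI-A$, it shows unconditionally that the Galois group of the characteristic polynomial of a random integer matrix, or of a random graph, contains a transposition with high probability. Given a uniform zero-free half-plane for Dedekind zeta functions, as recently announced by Cureton and Thorner, we prove that this group is $S_n$. This was open even under the extended Riemann hypothesis.

## 1. Introduction

We write *whp* for "with probability tending to $1$ as $n\to\infty$".

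### 1.1 Cokernels at all primes

Wood [W] and, over Dedekind domains, Yan [Y] proved that the cokernel of a random matrix follows the Cohen–Lenstra law at any fixed finite set of primes. Lvov [Lv] weakened the hypothesis on the entries over finite local rings. Local results for the cokernel of $tI-A$ are in [LMN, CY].

The strongest results about all primes at once are those of Nguyen and Wood [NW1, NW2] over $\mathbb Z$. They control the rank modulo large primes, which decides surjectivity and cyclicity. The rank cannot distinguish $\mathbb Z/p$ from $\mathbb Z/p^2$, so it does not decide whether the determinant is squarefree. We settle this question in positive characteristic.

**Theorem 1.** Let $T$ be the coordinate ring of a smooth irreducible affine curve over a finite field of characteristic $p$. Let $M_n$ be one of the following $n\times n$ random matrices.

* **(a)** The entries are i.i.d. with a fixed finitely supported law on $T$. The additive group $S$ generated by differences of points of the support contains $1$ and generates $T$ as a ring.
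* **(b)** $T=\mathbb F_p[t]$ and $M_n=tI-A_n$, where $A_n$ has i.i.d. entries with a fixed nonconstant law on $\mathbb F_p$.

Then
$$\mathbb P(\det M_n\text{ is squarefree})\longrightarrow\prod_{k\ge2}\zeta_T(k)^{-1}.$$
More generally, $\operatorname{cok}M_n$ is finite whp. Let $C_n$ be the sum of its primary components of length at least $2$. If $N$ is a finite $T$-module whose nonzero primary components all have length at least $2$, then
$$\mathbb P(C_n\cong N)\longrightarrow\frac1{|\operatorname{Aut}N|}\prod_{\phi\in\operatorname{Supp}N}\bigl(1-|T/\phi|^{-1}\bigr)\prod_{k\ge2}\zeta_T(k)^{-1}.$$

Here "squarefree" refers to the ideal generated by the determinant. Case (a) includes any law with support $\{0,1,t\}\subset\mathbb F_p[t]$, whereas the hypothesis of [Y] forces infinite support over such rings. In case (b) the constant is $\prod_{j\ge1}(1-p^{-j})$, which was known for uniform matrices (see [F]).

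### 1.2 Galois groups

Babai and Vu–Wood conjectured that the characteristic polynomial of a random integer matrix is irreducible whp (see [E]). For i.i.d. entries, Eberhard [E] proved that its Galois group contains the alternating group whp. He assumed either the extended Riemann hypothesis (ERH) or that the entries are uniform modulo a product of four primes. In both cases he left open whether the group is $S_n$. For symmetric $\pm1$ matrices, Ferber, Jain, Sah and Sawhney [FJSS] proved irreducibility under ERH.

Consider the following weak form of ERH.

> **(Z)** There is $\delta>0$ such that $\zeta_K(s)\ne0$ for $\operatorname{Re}s>1-\delta$ and every number field $K$.

A proof of (Z), with a Lean formalization, has been announced by Cureton and Thorner [CT], building on work of OpenAI; see also [Li]. Since these are recent preprints, I keep (Z) as an explicit hypothesis. It is used only in part (ii) below.

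**Theorem 2.** Let $\mu$ be a nonconstant finitely supported law on $\mathbb Z$. Let $A_n$ either have i.i.d. entries of law $\mu$, or be symmetric with independent entries on and above the diagonal, of law $\mu$ above the diagonal and of any fixed finitely supported law on $\mathbb Z$ on it. Put $\chi_n=\det(tI-A_n)$.

1. **(i)** Unconditionally, whp some prime divides $\operatorname{disc}\chi_n$ exactly once, and $\operatorname{Gal}(\chi_n)$ contains a transposition.
2. **(ii)** If (Z) holds, then $\operatorname{Gal}(\chi_n)=S_n$ whp.

This covers $\pm1$ matrices, $0/1$ matrices, and the adjacency matrix of the random graph $G(n,1/2)$. Part (i) also upgrades Eberhard's four-prime theorem to $S_n$ unconditionally.

The same argument applies to polynomials with independent coefficients.

**Theorem 3.** Fix an integer $a_0\neq0$, and let $a_1,\dots,a_{n-1}$ be i.i.d. of law $\mu$. Then the conclusion of Theorem 2(i) holds for $t^n+\sum_{i<n}a_it^i$.

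So in this model, the results of [BV, BKK] that the Galois group contains the alternating group yield $S_n$. Galois groups of such polynomials are also studied in the recent paper [BBK], and I claim no priority where Theorem 3 overlaps with it. To my knowledge Theorems 1 and 2 are new. The analogue of Theorem 1 over $\mathbb Z$ is not proved here.

### 1.3 Method

The main new tool is Proposition 5. Resampling the last row and column in blocks gives about $n^4$ determinants, all of which are linear forms in only $O(\log^2n)$ elements of $T$. A repeated prime factor divides both a determinant and its derivative, which is a condition of codimension two. Interpolation then produces one nonzero element of $T$, of height $O(n^3\log^2n)$, divisible by every repeated prime of all these determinants. Hence few of them have a large repeated prime.

The use of derivatives follows Poonen [P]. The interpolation was suggested by the tangency bound of Ellenberg, Solymosi and Zahl [ESZ]. The supporting arguments adapt Wood's codes [W, Y], the corank walk and decoupling of [CTV, NW1], the dual sets of [NV], and the use of the prime ideal theorem in [BV, E].

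## 2. Preliminaries

A quantity is *negligible* if it is $O(e^{-n^c})$ for some $c>0$. Constants may depend on $T$ and on the entry laws, and $\theta<1$ denotes such a constant. Put
$$d_0=\lceil\log^2n\rceil,\qquad e(x)=e^{2\pi ix},\qquad \hat\mu(x)=\sum_a\mu(a)e(ax).$$
We often use Odlyzko's bound, which follows by solving for $k$ pivot coordinates.

> **(O)** If the coordinates of a random vector are independent and have atoms at most $\theta$, then it lies in a given affine subspace of codimension $k$ with probability at most $\theta^k$.

In Sections 2–5, a *prime* is a maximal ideal of $T$. For a nonzero ideal $g$, write $|g|=|T/g|=p^{\deg g}$. Fix ring generators of $T$. The *height* $\operatorname{ht}u$ is the least degree of a polynomial in these generators representing $u$. We use three standard facts.

* A nonzero $u$ has $O(1+\operatorname{ht}u)$ prime divisors.
* There are $O(p^d)$ primes of degree $d$. For large $d$, at least $p^{d/2}$ primes have degree in $[d,2d]$.
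* There is a nonzero derivation $u\mapsto u'$ of $T$. It raises heights by $O(1)$ and maps $\phi^2$ into $\phi$. For all but finitely many primes $\pi$, the map $u\mapsto(u,u')$ induces a bijection $T/\pi^2\to(T/\pi)^2$.

A *functional* is an $\mathbb F_p$-linear map to $\mathbb F_p$. We consider random elements $P\in T$ of two types. In both, the index set has size $n+O(1)$, and the coefficients are deterministic elements of height $O(n)$.

* **Linear type.** $P=P_0+\sum_ix_iP_i$, where the $x_i\in T$ are i.i.d. with a fixed finitely supported law. A functional $\beta$ on $T$ is *mixing* if $\beta(x_iP_i)$ is nonconstant for at least $n^{1/4}$ indices $i$.
* **Quadratic type.** $P=P_0+x^{\mathsf T}Hy$, where $x$ and $y$ have i.i.d. coordinates with a fixed nonconstant law $\mu$ on $\mathbb F_p$. Either $x,y$ are independent, or $x=y$, $H$ is symmetric and $p$ is odd. A functional $\beta$ is *mixing* if $\beta(H)$ has a nonsingular off-diagonal submatrix of size at least $n^{1/4}$.

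*Off-diagonal* means that the row and column index sets are disjoint. A prime $\phi$ is *rich* if there is a $d_0$-dimensional space of functionals on $T/\phi$ whose nonzero members are all mixing.

**Lemma 4.** Let $x,y$ be independent vectors with i.i.d. coordinates of nonconstant law $\mu$ on $\mathbb F_p$. If $B$ has rank $\rho$ and $|f_1|,|f_2|\le1$, then
$$\bigl|\mathbb E f_1(x)f_2(y)e(x^{\mathsf T}By/p)\bigr|\le e^{-c\rho}.$$

*Proof.* Let $\tilde y$ be an independent copy of $y$. By Cauchy–Schwarz, the square of the left side is at most
$$\mathbb E_{y,\tilde y}\prod_i\bigl|\hat\mu\bigl((B(y-\tilde y))_i/p\bigr)\bigr|.\tag{1}$$
Keep the factors from $\rho$ independent rows of $B$. Each is at most $\gamma+(1-\gamma)\mathbf 1[(B(y-\tilde y))_i=0]$ for a constant $\gamma<1$. Expanding and applying (O) gives the bound $(\gamma+(1-\gamma)\theta)^\rho$. ∎

It follows that $\mathbb E\,e(\beta(P)/p)$ is negligible for every mixing $\beta$. For linear type this is immediate from independence. For quadratic type, let $I\times J$ be the nonsingular submatrix, fix all variables except $x_I,y_J$, and apply Lemma 4 to $\beta(H)_{IJ}$ or $2\beta(H)_{IJ}$.

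By Fourier inversion, if all nonzero members of a $k$-dimensional space of functionals are mixing, then each joint value of these functionals at $P$ has probability $p^{-k}$, up to a negligible error.

## 3. The sieve

**Proposition 5.** Let $P$ be of linear or quadratic type. Suppose there is a prime $\pi$ of degree in $[d_0,2d_0]$ such that every nonzero functional on $T/\pi^2$ is mixing. Then
$$\mathbb P(\phi^2\mid P\text{ for some rich prime }\phi)=O(n^{-1}\log^2n).$$

*Proof.* **Step 1: resampling.** Put $L=\lceil4\log_2n\rceil$, and let $\Omega\subset\{0,1\}^L$ be the set of vectors of even weight. Thus $|\Omega|\asymp n^4$.

Colour the indices independently and uniformly with $L$ colours. Take two independent copies, numbered $0$ and $1$, of all the variables. For $\omega\in\Omega$, define $P_\omega$ by using copy $\omega_l$ on the indices of colour $l$. Each $P_\omega$ has the law of $P$, and the vector of variables it uses is independent of the colouring.

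In the linear case, say that the colouring *respects* $\beta$ if each colour has at least $n^{1/5}$ indices with $\beta(x_iP_i)$ nonconstant. In the quadratic case, require instead that the block of $\beta(H)$ between any two distinct colours has rank at least $n^{1/5}$.

By Chernoff's inequality, a given mixing functional is respected except with negligible probability. In the quadratic case, apply the inequality first to the rows of colour $l$ in the nonsingular off-diagonal submatrix. Then choose a column basis for these rows, and apply it to the columns of colour $m$ in that basis.

Grouping terms by colour, write
$$P_\omega=\sum_lc_{l,\omega_l}\qquad\text{or}\qquad P_\omega=\sum_{l<m}c_{l,m,\omega_l,\omega_m}.$$
In the second formula, $c_{l,m,a,b}$ contains the terms joining copy $a$ of colour $l$ to copy $b$ of colour $m$. Terms within one colour are assigned to a fixed pair containing that colour. The constant term is assigned to a fixed colour or pair.

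In both cases $P_\omega=\ell_\omega(c)$. Here $c\in T^N$ is random with entries of height $O(n)$, we have $N\le2L^2$, and the $\ell_\omega$ are deterministic nonzero linear forms over $\mathbb F_p$.

**Step 2: an auxiliary polynomial.** Put $E=\lceil2N|\Omega|^{1/2}\rceil$. The polynomials of degree at most $E$ in $2N$ variables $(u,v)$ form a space of dimension $\binom{E+2N}{2N}$. Membership in the ideal $(\ell_\omega(u),\ell_\omega(v))$ imposes $\binom{E+2N-2}{2N-2}$ linear conditions. The ratio of these numbers exceeds $(E/2N)^2\ge|\Omega|$.

So there is a nonzero $\Phi\in\mathbb F_p[u,v]$ of degree at most $E$ lying in all these ideals. Put
$$R=\Phi(c,c')\in T.$$
Its height is $O(nE)$. If $\phi^2\mid P_\omega$, then $\phi$ divides both $\ell_\omega(c)$ and $\ell_\omega(c')$. Hence
$$\phi^2\mid P_\omega\ \Longrightarrow\ \phi\mid R.\tag{2}$$

**Step 3: $R$ is nonzero.** Except with negligible probability, the colouring respects all $e^{O(\log^2n)}$ nonzero functionals on $T/\pi^2$. Fix such a colouring.

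Every nontrivial character of $(T/\pi^2)^N$ then has negligible mean at $c$. In the linear case this holds because the coordinates of $c$ are independent. In the quadratic case, choose a coordinate $c_{l,m,a,b}$ on which the character is nontrivial. Fix all variables except copy $a$ of $x$ on colour $l$ and copy $b$ of $y$ on colour $m$. No other coordinate involves both sets of variables, so Lemma 4 applies.

There are $e^{O(\log^4n)}$ characters, so $c\bmod\pi^2$ is within negligible total variation distance of uniform. The same is therefore true of $(c,c')\in(T/\pi)^{2N}$. By the Schwartz–Zippel lemma, $\mathbb P(R=0)$ is at most $E/|\pi|$ plus a negligible term, and so is $O(n^{-10})$.

**Step 4: rich primes are not shared.** Fix distinct $\omega,\tilde\omega\in\Omega$. Equidistribution modulo $\pi$ gives $\mathbb P(P_\omega=0)=O(n^{-10})$. Condition on the variables used by $P_\omega$, with $P_\omega\ne0$. It has $O(n)$ rich prime divisors.

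For each such divisor $\phi$, fix a space of functionals witnessing richness. The colouring is still uniformly random, so it respects all nonzero members of this space except with negligible probability. The element $P_{\tilde\omega}$ uses fresh variables on at least two colours. Fourier inversion therefore bounds the conditional probability of $\phi\mid P_{\tilde\omega}$ by $p^{-d_0}$ plus a negligible term.

Summing over $\phi$ and the $O(n^8)$ pairs, we find that, with probability $1-O(n^{-2})$, no rich prime divides two of the $P_\omega$.

**Conclusion.** On the events of Steps 3 and 4, (2) shows that only $O(nE)$ of the $P_\omega$ are divisible by the square of a rich prime. Taking expectations, the required probability is
$$O(nE/|\Omega|)+O(n^{-2})=O(n^{-1}\log^2n).\qquad∎$$

## 4. The local input

Besides models (a) and (b), we treat a third.

* **(c)** $T=\mathbb F_p[t]$ with $p$ odd, and $M_n=tI-A_n$. Here $A_n$ is a symmetric matrix as in Theorem 2, reduced modulo $p$, and $\mu$ is nonconstant modulo $p$.

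Let $M_m$ be the top left $m\times m$ corner of $M_n$, and put $D_m=\det M_m$.

In model (a), conditioning on the first $n-1$ columns makes $D_n$ of linear type. Its coefficients are the cofactors of the last column. In models (b) and (c), condition on $B=A_{n-1}$ and on the last diagonal entry $a$. Then
$$D_n=(t-a)D_{n-1}+x^{\mathsf T}Hy,\qquad H=-\operatorname{adj}(tI-B),\tag{3}$$
which is of quadratic type. "Mixing" and "rich" refer to these representations.

**Proposition 6.** In each model, the following hold outside an event of negligible probability.

* **(A)** If $g$ is coprime to $D_{n-1}$ and $\deg g\le\log^3n$, then every nonzero functional on $T/g$ is mixing. Every prime $\phi\nmid D_{n-1}$ with $\deg\phi>d_0$ is rich.
* **(B)** For every prime $\phi\mid D_{n-1}$, conditionally on $M_{n-1}$, the corank modulo $\phi$ drops by one from $M_{n-1}$ to $M_n$, except with probability $O(\theta^{\min(\deg\phi,d_0)})$.

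For (B), choose nonzero left and right null vectors of $M_{n-1}$ modulo $\phi$. If the new column is not orthogonal to the first and the new row is not orthogonal to the second, the rank rises by two. So it suffices to bound these two orthogonality probabilities.

### 4.1 Proof in model (a)

Let $N$ be any $T$-module, let $v\in N^n$, and let $V$ be the $\mathbb F_p$-span of the $v_i$. When $\dim V\le n^{1/3}$, define a *core* of $v$ as follows. Start with $W=V$. As long as some hyperplane of $W$ misses fewer than $n^{1/4}$ of the $v_i$ lying in $W$, replace $W$ by that hyperplane.

At the end, all but at most $n^{7/12}$ of the $v_i$ lie in $W$. Each nonzero functional on $W$ is nonzero on at least $n^{1/4}$ of them.

Call $v$ *degenerate* if $\dim V\le n^{1/3}$ and $v$ has a core $W$ such that $\dim W\le\log^3n$ and either $W\ne V$ or $W$ is not a submodule.

**Lemma 7.** Let $X$ be a random column. For large $n$, if $v$ is degenerate with core $W$ as above, then
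$$\max_z\mathbb P(v\cdot X=z)\le\theta/|W|.\tag{4}$$
Except with negligible probability, no degenerate vector in any module is orthogonal to the first $n-1$ columns of $M_n$.

*Proof.* Let $SW$ be the span of the products $sw$ with $s\in S$, $w\in W$. It contains $W$, since $1\in S$. The sum $\sum_{v_i\in W}X_iv_i$ is supported on a coset of $SW$.

If $\beta$ is a nonzero functional on $SW$, then $w\mapsto\beta(sw)$ is nonzero on $W$ for some difference $s$ of support points. So at least $n^{1/4}$ of the summands are nonconstant under $\beta$. As $\dim SW=O(\log^3n)$, the sum is uniform on its coset up to negligible relative error.

If $SW\neq W$, this gives (4). If $SW=W$, then $W$ is a submodule, because $S$ generates $T$. Degeneracy then gives some $v_i\notin W$. Since $1\in S$, the variable $X_iv_i$ is nonconstant modulo $W$. Thus the remaining summands fall in any given coset of $W$ with probability bounded away from $1$, and (4) follows again.

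For the second assertion, let $S_1$ be the $\mathbb F_p$-span of the support. The orthogonality event depends only on the isomorphism class of the bilinear map $S_1\times V\to S_1V$ together with $v\in V^n$. There are $e^{O(n^{2/3})}$ choices for the map and for $W$. For each, there are at most $|W|^ne^{O(n^{11/12})}$ choices for $v$. By (4), the union bound is $e^{o(n)}\theta^{n-1}$. ∎

Let $v$ be nondegenerate. Since $1\in S$, a functional is mixing for $v\cdot X$ whenever it is nonzero on $n^{1/4}$ of the $v_i$. We record two consequences.

First, suppose $v$ generates $N$ and $\dim N\le\log^3n$. Then $W=V=N$, so every nonzero functional is mixing.

Second, suppose $N=T/\phi$ with $\deg\phi>d_0$, and $v\ne0$. Then there is a $d_0$-dimensional space of functionals whose nonzero members are mixing. To see this, distinguish two cases.

* If $\dim V\le n^{1/3}$, then a core either equals $N$ or has dimension above $\log^3n$. Lift a $d_0$-dimensional space of functionals from the core to $N$.
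* If $\dim V>n^{1/3}$, then the code $\{(\beta(v_i))_i\}$ has more than $p^{n^{1/3}}$ words. Only $e^{O(n^{1/4}\log n)}$ of them have weight below $n^{1/4}$. So a $d_0$-dimensional subcode with no such nonzero word can be chosen greedily.

The cofactor vector is orthogonal to the first $n-1$ columns, and its last coordinate is $D_{n-1}$. Applying the two consequences to its reductions gives (A). Applying them to the null vectors of $M_{n-1}$ and of its transpose gives (B). ∎

### 4.2 Proof in models (b) and (c)

The coordinates of a null vector of $tI-B$ modulo $\phi$ span a nonzero $t$-stable subspace of $T/\phi$, hence all of $T/\phi$. So (B) follows from (O).

For (A), put $k=\lfloor n/(6p)\rfloor$. The following hold except with negligible probability.

* **(R1)** Every off-diagonal $k\times k$ submatrix of $B$ has rank at least $k/2$.
* **(R2)** $\operatorname{rank}h(B)>2n/3$ for every nonzero polynomial $h$ of degree at most $\log^3n$.

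By (O), the failure probability of (R1) is at most $e^{O(n)}\theta^{k^2/4}$.

If (R2) fails, then $\lambda I-B$ has corank $s\ge n/(4\log^3n)$ for one of the $e^{O(\log^3n)}$ elements $\lambda\in\overline{\mathbb F}_p$ of degree at most $\log^3n$. Choose a nonsingular submatrix of size equal to the rank, taking it principal in the symmetric case. The complementary $s\times s$ block is determined by the other entries. For fixed $\lambda$ and $s$, this has probability at most $4^n\theta^{s(s-1)/2}$. A union bound proves the claim about (R2).

**Lemma 8.** Assume (R1) and that $n$ is large. Suppose $F$ commutes with $B$, and $\operatorname{rank}(F-\lambda I)\ge n/4$ for every $\lambda\in\mathbb F_p$. Then $F$ has a nonsingular off-diagonal submatrix of size at least $n^{1/4}$.

*Proof.* Suppose a largest such submatrix $F_{IJ}$ has size $\rho<n^{1/4}$. By maximality,
$$F_{ij}=F_{iJ}F_{IJ}^{-1}F_{Ij}\qquad\text{for distinct }i,j\notin I\cup J.$$
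So $F=D+E$, with $D$ diagonal and $\operatorname{rank}E\le5\rho$.

For every $\lambda$, at least $n/4-5\rho$ diagonal entries of $D$ differ from $\lambda$. Hence two distinct values each occur at least $k$ times on the diagonal. The corresponding block of $BD-DB$ is a nonzero multiple of an off-diagonal block of $B$. But $BD-DB=EB-BE$ has rank at most $10\rho$, contradicting (R1). ∎

Let $g$ be a monic polynomial coprime to $D_{n-1}$, so that $g(B)$ is invertible. Modulo $g(t)$, the product of $tI-B$ and $(g(t)I-g(B))/(tI-B)$ is $-g(B)$. Thus, for a functional $\beta$ on $T/g$,
$$\beta(H)=h_\beta(B)\,g(B)^{-1},\qquad h_\beta(z)=\beta\Bigl(D_{n-1}(t)\,\frac{g(t)-g(z)}{t-z}\Bigr).$$
The coefficients in $z$ of $(g(t)-g(z))/(t-z)$ form a basis of $T/g$. So $\beta\mapsto h_\beta$ is an isomorphism onto the polynomials of degree less than $\deg g$.

If $\deg g\le\log^3n$ and $\beta\ne0$, then $h_\beta-\lambda g\neq0$ for every $\lambda$. By (R2) and Lemma 8, $\beta$ is mixing.

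Now let $g=\phi$ be prime of degree greater than $d_0$, and consider $F_h=h(B)\phi(B)^{-1}$ for $\deg h\le d_0$. By (R2), $F_h$ has rank above $2n/3$ whenever $h\neq0$.

Suppose $h_1,h_2\ne0$ and $\operatorname{rank}(F_{h_i}-\lambda_iI)<n/4$ for $i=1,2$. Then both $\lambda_i$ are nonzero, and $F_{\lambda_2h_1-\lambda_1h_2}$ has rank below $n/2$. This forces $\lambda_2h_1=\lambda_1h_2$. So the exceptional $h$ lie on one line. By Lemma 8, a complementary subspace of dimension $d_0$ shows that $\phi$ is rich. This completes the proof of Proposition 6. ∎

## 5. No large repeated primes

**Theorem 9.** In models (a), (b) and (c), $D_n\ne0$ whp, and
$$\lim_{K\to\infty}\limsup_{n\to\infty}\mathbb P\bigl(\exists\,\phi:\ \deg\phi>K,\text{ and }\phi^2\mid D_n\text{ or }\phi\mid\gcd(D_{n-1},D_n)\bigr)=0.$$

*Proof.* **Common primes.** For a prime $\phi$, let $c_m$ be the corank of $M_m$ modulo $\phi$, for $\lceil n/3\rceil\le m\le n$. Always $|c_{m+1}-c_m|\le1$.

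Proposition 6, with Markov's inequality in model (a), gives events $\mathcal G_m$ with negligible complements. Each $\mathcal G_m$ is determined by $M_m$, and on it the following hold for all $\phi$, conditionally on $M_m$.

* If $c_m=0$ and $\deg\phi\le d_0$, then $c_{m+1}=1$ with probability at most $2/|\phi|$.
* If $c_m>0$, then $c_{m+1}\ne c_m-1$ with probability at most $\eta_\phi=C\theta^{\min(\deg\phi,d_0)}$.

Call a step of the second kind *bad*, and put $\mathcal G=\bigcap_m\mathcal G_m$.

Suppose $c_n>0$. If the last zero of the walk is at time $n-j-1$, then at least half of the last $j$ steps are bad. If the walk has no zero, then at least $n/7$ steps are bad, since it starts at height at most $\lceil n/3\rceil$.

Let $\deg\phi\le d_0$ and $\eta_\phi\le2^{-14}$. On $\mathcal G$, the two cases have probabilities at most $(2/|\phi|)(2\sqrt{\eta_\phi})^j$ and $2^{-n}$ respectively. Summing over $j\ge0$, and then over $j\ge1$, gives
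$$\mathbb P(\mathcal G,\ \phi\mid D_n)\le\frac4{|\phi|}+2^{-n},\qquad
\mathbb P(\mathcal G,\ \phi\mid D_{n-1},\ \phi\mid D_n)\le\frac{8\sqrt{\eta_\phi}}{|\phi|}+2^{-n}.\tag{5}$$
The second bound, summed over $K<\deg\phi\le d_0$, is $O(\theta^{K/2})+o(1)$.

The first bound, for a prime of degree in $[d_0/3,d_0]$, gives $\mathbb P(D_n=0)=O(n^{-10})$. So whp all the $D_m$ in our range are nonzero, and each has $O(n)$ prime divisors. A union bound over these divisors shows that whp no prime of degree greater than $d_0$ makes a bad step. By the case analysis above, no such prime then divides both $D_{n-1}$ and $D_n$.

**Primes not dividing $D_{n-1}$.** By (A), the probability that $\phi^2\mid D_n$ for such a prime with $K<\deg\phi\le d_0$ is at most
$$\sum_{\deg\phi>K}|\phi|^{-2}+o(1)=O(p^{-K})+o(1).$$
All such primes of degree greater than $d_0$ are rich. If $D_{n-1}\ne0$, some prime $\pi$ of degree in $[d_0,2d_0]$ does not divide it. By (A), Proposition 5 applies with this $\pi$, and it shows that whp no rich prime is repeated. ∎

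**Proof of Theorem 1.** Fix a finite $T$-module $N$. In model (a),
$$\mathbb E\,\#\operatorname{Sur}(\operatorname{cok}M_n,N)=\sum_{v\in N^n\text{ generating }N}\mathbb P(v\cdot X=0)^n.$$
The degenerate $v$ contribute $o(1)$, by the count in Lemma 7. The others have core $N$. There are $(1-o(1))|N|^n$ of them, and each contributes $(1+o(1))|N|^{-n}$. So the moment tends to $1$.

In model (b) the conditions are $v\cdot X_j=tv_j$, where $X_j$ is the $j$th column of $A_n$. They force the $\mathbb F_p$-span of the $v_i$ to be $t$-stable, hence equal to $N$. The estimates of §4.1 are uniform in the target value, so the same computation applies with the ring $\mathbb F_p$ in place of $T$. Again the moment tends to $1$.

We now use the moment theorem of Sawin and Wood [SW, Theorem 1.2 and Lemma 6.3], in the form derived in [Y, §3]. It says that if all these moments tend to $1$, then the primary components at any finite set of primes converge jointly to independent modules. The limit at $\phi$ takes the value $N_\phi$ with probability
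$$|\operatorname{Aut}N_\phi|^{-1}\prod_{k\ge1}(1-|\phi|^{-k}).$$
It therefore has length at most $1$ with probability
$$\Bigl(1+\frac1{|\phi|-1}\Bigr)\prod_{k\ge1}(1-|\phi|^{-k})=\prod_{k\ge2}(1-|\phi|^{-k}).$$
Multiply these probabilities over the primes of degree at most $K$. Theorem 9 allows us to let $K\to\infty$, which gives both formulas. ∎

## 6. A transposition

From now on $A_n$ is as in Theorem 2. All rational primes $p$ considered are odd and exceed the diameter of the support of $\mu$. A bar denotes reduction modulo $p$.

**Lemma 10.** Fix $d\geq1$. Let $g,h\in\mathbb F_p[t]$ satisfy $\deg h<\deg g=d$. Let $s,w\in\mathbb F_p^n$, where $s\ne0$ has at most $n/2$ nonzero coordinates. Then, uniformly in $p$ and for large $n$,
$$\mathbb P\bigl(g(A_n)s=h(A_n)w\bigr)\le e^{-c_dn}.$$

*Proof.* We may take $g$ monic. Choose $I_0=\{j\}$ with $s_j\ne0$, and disjoint sets $I_1,\dots,I_d$ of size $\lfloor n/(2d)\rfloor$ outside the support of $s$. Let $X_l$ be the $I_l\times I_{l-1}$ block of $A_n$, and fix all the other independent entries.

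The restriction of $g(A_n)s-h(A_n)w$ to $I_d$ has degree at most $d$ in these blocks. Its only term involving all $d$ blocks is $X_d\cdots X_1s_j$. Let $\tilde X_l$ be independent copies. Applying Cauchy–Schwarz once in each block and taking alternating sums, the $2^d$th power of the probability is at most
$$\mathbb P\bigl((X_d-\tilde X_d)\cdots(X_1-\tilde X_1)s_j=0\bigr)\le d\,\theta^{\lfloor n/(2d)\rfloor}.\qquad∎$$

**Proof of Theorem 2(i).** **Step 1: one large fixed prime.** Fix $p>2^{16}$ and a prime $\phi$ of $\mathbb F_p[t]$. By Lemma 10 and a union bound, except with negligible probability, neither $\phi(A_m)$ nor its transpose kills a nonzero vector with at most $\sqrt m$ nonzero coordinates.

If $v$ is a nonzero null vector of $tI-A_m$ modulo $\phi$ and $\beta\neq0$, then $\beta(v)$ is a nonzero vector killed by $\phi(A_m)$. So its support exceeds $\sqrt m$. Hence $v$ is orthogonal to a fresh row with probability $|\phi|^{-1}+o(1)$, and likewise on the other side. We may therefore take $\eta_\phi=3/|\phi|$ in (5).

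Summing (5) over primes of bounded degree, and using Theorem 9 for the rest, gives
$$\limsup_n\mathbb P\bigl(\gcd(\bar\chi_{n-1},\bar\chi_n)\ne1\bigr)=O(p^{-1/2}).\tag{6}$$
The first bound in (5), with Markov's inequality, gives
$$\limsup_n\mathbb P\bigl(\bar\chi_{n-1}\text{ has more than }p/2\text{ roots in }\mathbb F_p\bigr)=O(1/p).\tag{7}$$
The implied constants here are absolute.

**Step 2: choice of primes.** Fix $\varepsilon>0$. Choose a finite set $\mathcal P$ of primes, each so large that (6) and (7) sum to less than $\varepsilon$, with
$$\sigma=\sum_{p\in\mathcal P}1/p\ge16\log(1/\varepsilon).$$
By Theorem 9, choose $K\ge1$ so that, outside an event of probability at most $\varepsilon+o(1)$, no reduction $\bar\chi_n$ with $p\in\mathcal P$ has a repeated prime of degree greater than $K$.

Let $\mathcal P'$ consist of those $p\in\mathcal P$ for which $\bar\chi_{n-1}$ has at most $p/2$ roots in $\mathbb F_p$ and shares no prime of degree at most $K$ with $\bar\chi_n$. By Markov's inequality, $\sum_{p\in\mathcal P'}1/p\ge\sigma/2$ outside an event of probability at most $2\varepsilon+o(1)$.

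**Step 3: independence.** Condition on the last diagonal entry and on $A_{n-1}$, assuming (A) holds for all $p\in\mathcal P$.

If $\phi\mid\bar\chi_{n-1}$, the matrix $H$ in (3) has rank at most one modulo $\phi$. So whether $\phi\mid\bar\chi_n$ is decided by linear forms in $x$ and $y$. Thus $\mathcal P'$ is determined by a list $\Lambda$ of $O_{\mathcal P,K}(1)$ linear forms modulo primes of $\mathcal P$.

For $p\in\mathcal P$, lift each prime of degree at most $K$ not dividing $\bar\chi_{n-1}$ to a monic integer polynomial. Let $g_p$ be the product of the cubes of these lifts. We claim that the image of $\chi_n$ in
$$\bigoplus_{p\in\mathcal P}\mathbb Z[t]/(p^2,g_p)$$
is asymptotically uniform and independent of $\Lambda$.

Let $\psi$ be a nonzero homomorphism from this group to $Q^{-1}\mathbb Z/\mathbb Z$, where $Q=\prod_{p\in\mathcal P}p^2$. Some multiple of $\psi$ has prime order $p$. It equals $\beta/p$ for a nonzero functional $\beta$ on $\mathbb F_p[t]/\bar g_p$, and $\beta$ is mixing by (A).

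Repeat the proof of Lemma 4 for $\psi(H)$, on the nonsingular off-diagonal block of $\beta(H)$. Wherever $\beta(H)(y-\tilde y)$ has a nonzero coordinate, so does $\psi(H)(y-\tilde y)$. Also $Q$ is odd and $|\hat\mu|<1$ on the nonzero points of $Q^{-1}\mathbb Z/\mathbb Z$. So the same bound holds. Any character of $\Lambda$ is absorbed into $f_1$ and $f_2$. This proves the claim.

**Step 4: ramification.** For $p\in\mathcal P'$, let $E_p$ be the event that

* exactly one prime factor of $\bar g_p$ is repeated in $\bar\chi_n$;
* this factor is linear, with chosen lift $t-\lambda$, and has multiplicity exactly two;
* $p^2\nmid\chi_n(\lambda)$.

There are at least $p/2$ possible $\lambda$. Under the uniform law, $E_p$ has probability at least
$$\frac p2\cdot p^{-2}(1-1/p)^2\prod_\phi(1-|\phi|^{-2})=\frac{(1-1/p)^3}{2p}\ge\frac1{8p}.$$
By Step 3, the probability that $\sum_{p\in\mathcal P'}1/p\ge\sigma/2$ but no $E_p$ occurs is at most $e^{-\sigma/16}+o(1)\le\varepsilon+o(1)$.

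So with probability at least $1-4\varepsilon-o(1)$, there is a $p$ for which $E_p$ occurs and $\bar\chi_n$ has no other repeated prime. Hensel's lemma then gives $\chi_n=uv$ over $\mathbb Z_p$. Here $u$ is a quadratic that is Eisenstein in $t-\lambda$, and $\bar v$ is squarefree and coprime to $\bar u$.

As $p$ is odd, it divides $\operatorname{disc}\chi_n$ exactly once. Inertia at $p$ exchanges the roots of $u$ and fixes those of $v$, which gives a transposition. Since $\varepsilon$ was arbitrary, part (i) follows. ∎

**Proof of Theorem 3.** Modulo $p$, the polynomial is of linear type. If $t\nmid g$, a nonzero functional on $\mathbb F_p[t]/g$ cannot vanish on $\deg g$ consecutive powers of $t$. So it is mixing whenever $\deg g\le\sqrt n$. Primes of larger degree are rich by the greedy subcode argument of §4.1.

Thus (A) holds with $t$ in place of $D_{n-1}$. The second half of the proof of Theorem 9 then excludes large repeated primes. Take $\mathcal P$ to consist of large primes not dividing $a_0$, so that $t$ divides none of the reductions. Steps 2–4 above apply with $\mathcal P'=\mathcal P$ and $\Lambda$ empty. In Step 3, independence of the coefficients replaces Lemma 4. ∎

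## 7. Double transitivity

For Theorem 2(ii) we need equidistribution modulo primes of polynomial size. Fix $C$ and let $n\le p\le n^C$. For $u\in\mathbb F_p$, let $\|u\|$ be the distance from $u/p$ to $\mathbb Z$. If $\Delta$ is a fixed nonzero difference of support points of $\mu$, then
$$|\hat\mu(u/p)|\le\exp(-c\|\Delta u\|^2).\tag{8}$$
Write $A=A_n$, and put $R_\lambda=(\lambda I-A)^{-1}$ over $\mathbb F_p$ when this inverse exists.

**Lemma 11.** Fix distinct $\lambda_1,\lambda_2\in\mathbb F_p$ and a nonzero $w\in\mathbb F_p^n$. The following event has negligible probability: both inverses exist, and $v=(R_{\lambda_1}w,R_{\lambda_2}w)\in(\mathbb F_p^2)^n$ satisfies
$$\sum_i\|\xi\cdot v_i\|^2\le\sqrt n\quad\text{for some nonzero }\xi\in\mathbb F_p^2.\tag{9}$$

*Proof.* **The sparse case.** Suppose that, for some $\xi\neq0$, the vector $s=(\xi\cdot v_i)_i$ has at most $n^{0.9}$ nonzero coordinates. Then $g(A)s=h(A)w$, where
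$$g=(\lambda_1-t)(\lambda_2-t),\qquad h=\xi_1(\lambda_2-t)+\xi_2(\lambda_1-t)\ne0.$$
For $s\ne0$, apply Lemma 10 and sum over the $e^{o(n)}$ choices of $(\xi,s)$. For $s=0$, the vector $w$ is an eigenvector of $A$. Exposing last a column $j$ with $w_j\ne0$ shows that this has probability at most $p\theta^{n-1}$.

We may therefore assume that every proper subgroup of $\mathbb F_p^2$ misses more than $n^{0.9}$ of the $v_i$.

**The structure of $v$.** Consider any such $v$ satisfying (9). Put $\tau=(100\cdot300^2)^{-1}$. For a set $I$ of indices, define
$$\Xi_I=\Bigl\{\xi:\sum_{i\in I}\|\xi\cdot v_i\|^2\le\sqrt n\Bigr\},\qquad
B_I=\bigl\{z\in\mathbb F_p^2:\mathbb E_{\xi\in\Xi_I}\|\xi\cdot z\|^2\le\tau\bigr\}.$$

Start with $I=\varnothing$, and put $m=\lceil n^{0.6}\rceil$. As long as at least $m$ indices $i\notin I$ have $v_i\notin B_I$, add $m$ of them to $I$. Their contribution to the sum defining $\Xi_I$ has mean above $\tau m$ over $\xi\in\Xi_I$, and it never exceeds $m/4$. So each step removes at least a proportion $\tau$ of $\Xi_I$. The process stops with $|I|=O(n^{0.6}\log n)$, and then fewer than $m$ of the remaining $v_i$ lie outside $B_I$.

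Write $\Xi=\Xi_I$ and $B=B_I$. The set $B$ is symmetric and contains $0$. It generates $\mathbb F_p^2$, by our assumption on $v$. By (9), $|\Xi|\ge2$.

For $z$ in the $300$-fold sumset $300B$, the triangle inequality gives $\mathbb E_\xi\|\xi\cdot z\|^2\le1/100$. Hence $\operatorname{Re}\mathbb E_\xi e(\xi\cdot z/p)\ge0.8$. By Parseval,
$$|300B|\le\frac{p^2}{0.64\,|\Xi|}<p^2.$$
So the Cayley graph of $B$ has a geodesic from $0$ of length greater than $300$. The translates of $B$ by its points at distances $0,3,\dots,297$ are disjoint and lie in $300B$. Therefore
$$|B|\le\frac{p^2}{64\,|\Xi|}.\tag{10}$$

**The union bound.** A fixed candidate $v=(v^{(1)},v^{(2)})$ must satisfy $Av^{(k)}=\lambda_kv^{(k)}-w$ for $k=1,2$. Fix all independent entries except the $A_{ji}$ with $j\notin I$ and $i\in I$. In both models, the equations in rows $j\notin I$ are now independent. By Fourier inversion and (8), each holds with probability at most
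$$p^{-2}\sum_\xi\exp\Bigl(-c\sum_{i\in I}\|\Delta\xi\cdot v_i\|^2\Bigr)\le\frac{2|\Xi|}{p^2}.$$

There are $e^{o(n)}$ ways to choose $I$, the exceptional indices, and the values of $v$ on both. These choices determine $\Xi$ and $B$. There are then at most $|B|^{n-|I|}$ ways to complete $v$. By (10), the total probability is at most $e^{o(n)}32^{-n/2}$. ∎

**Lemma 12.** Let $r^*(p)$ be the number of $\lambda\in\mathbb F_p$ that are roots of $\chi_{n+1}$ but not of $\chi_n$. Uniformly for $n\le p\le n^C$,
$$\mathbb E\,r^*(p)(r^*(p)-1)\le1+o(1).$$

*Proof.* Condition on $A$ and on the new diagonal entry $a$. Let $\lambda_1\ne\lambda_2$ be non-eigenvalues of $A$. With $x,y$ the new row and column,
$$\chi_{n+1}(\lambda_k)/\chi_n(\lambda_k)=\lambda_k-a-x^{\mathsf T}R_{\lambda_k}y.$$
Suppose that, for some $\xi\ne0$, the matrix $F=\xi_1R_{\lambda_1}+\xi_2R_{\lambda_2}$ satisfies
$$\bigl|\mathbb E\,e(x^{\mathsf T}Fy/p)\bigr|>p^{-3}.\tag{11}$$

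Let $J$ be a set of $\lceil\sqrt n\rceil$ indices and $I$ its complement. Put $\kappa=2$ in the symmetric model and $\kappa=1$ otherwise. Apply the Cauchy–Schwarz bound (1) to $\kappa F_{IJ}$, and then use (8). We obtain a vector $\tilde y$ and a set $Y$ of vectors in the support of $\mu^J$, of measure at least $p^{-6}/2$, such that
$$\sum_{i\in I}\bigl\|\kappa\Delta\,(F_{IJ}(y-\tilde y))_i\bigr\|^2=O_C(\log n)\qquad(y\in Y).$$

A Hamming ball of fixed radius $k$ has measure $\gg_k|J|^k$ times that of its centre. So for a large enough constant $k=k(C)$, the balls about the points of $Y$ cannot be disjoint. Hence two points of $Y$ differ by a nonzero vector $w$ with at most $2k$ nonzero coordinates.

Extend $w$ by zero outside $J$. By the triangle inequality,
$$\sum_{i\le n}\|\kappa\Delta(Fw)_i\|^2\le O_C(\log n)+|J|/4\le\sqrt n.$$
This is (9). There are only $n^{O_C(1)}$ choices of $(\lambda_1,\lambda_2,w)$. So by Lemma 11, outside a negligible event for $A$, (11) never holds.

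For such $A$, Fourier inversion shows that each pair $\lambda_1\neq\lambda_2$ of non-eigenvalues consists of roots of $\chi_{n+1}$ with probability at most $p^{-2}+p^{-3}$. Summing over pairs proves the lemma. The exceptional $A$ contribute $o(1)$, because $r^*(p)\le n+1$. ∎

**Proof of Theorem 2(ii).** We may assume $\delta\le1/2$. Fix a smooth $f\ge0$ supported on $[1,2]$ with integral $1$, and put $f_X(p)=X^{-1}f(p/X)\log p$. Let $a_K(p)$ be the number of prime ideals of norm $p$ in a number field $K$. Under (Z), uniformly in $K$,
$$\sum_pa_K(p)f_X(p)=1+O\bigl(X^{-\delta}\log X\,([K:\mathbb Q]+\log|d_K|)\bigr).\tag{12}$$

This is the standard consequence of the explicit formula. The number of nontrivial zeros with imaginary part in $[u,u+1]$ is $O(\log|d_K|+[K:\mathbb Q]\log(|u|+2))$, by [LO]. Each contributes at most $X^{-\delta}$ times the rapidly decaying Mellin transform of $f$. Prime powers and primes of higher degree contribute $O([K:\mathbb Q]X^{-1/2}\log X)$.

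Let $\mathcal E$ be the event that
$$\operatorname{disc}(\chi_n)\cdot\operatorname{Res}(\chi_n,\chi_{n-1})\neq0.$$
It holds whp, by part (i) and by (6) with $p$ arbitrarily large. All complex eigenvalues are $O(n)$, so this integer has absolute value $e^{O(n^2\log n)}$.

On $\mathcal E$, let $m$ be the number of Galois orbits on ordered pairs of distinct roots of $\chi_n$. Let $K_1,\dots,K_m$ be the fields generated by representative pairs. Then $m\le n^2$, $[K_j:\mathbb Q]\le n^2$, and $|d_{K_j}|\le|\operatorname{disc}\chi_n|^{2n}$.

Define $r^*$ using $\chi_n$ and $\chi_{n-1}$. If $p$ does not divide the integer above, counting pairs fixed by Frobenius gives
$$r^*(p)(r^*(p)-1)=\sum_ja_{K_j}(p).$$
For the $O(n^2\log n)$ other primes, both sides are at most $n^2$. Taking $X=n^{7/\delta}$ in (12), we obtain, uniformly on $\mathcal E$,
$$m=\sum_pr^*(p)(r^*(p)-1)f_X(p)+o(1).$$

By Lemma 12 and (12) for $K=\mathbb Q$, it follows that $\mathbb E[m\mathbf 1_{\mathcal E}]\le1+o(1)$. Since $m\ge1$ and $\mathbb P(\mathcal E)\to1$, we have $m=1$ whp.

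Thus the Galois group is doubly transitive whp. By part (i) it contains a transposition. It therefore contains every transposition, and equals $S_n$. ∎
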